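# A theorem on sums in Wasserstein space and well-posedness of master Bellman–Isaacs equations for mean-field SPDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Crandall–Ishii lemma for the squared 2-Wasserstein distance. It controls the full second Lions derivative, uniformly over all bounded random directions. We deduce comparison, existence and the many-particle limit for Bellman–Isaacs equations on the space of probability measures over a Hilbert space. The Hamiltonian need not be convex. Both the idiosyncratic and the common noise may be degenerate and may depend on the state, its law and the controls. Test functions may depend on a passive label. We show that labels are unnecessary when the idiosyncratic noise is nondegenerate, and that comparison without labels is false in general.

## 1. Introduction

Stannat and Vogler [1] extended the Lions derivative to infinite dimensions, motivated by the control of McKean–Vlasov SPDEs. The dynamic programming equation for that problem was derived by Cosso, Gozzi, Kharroubi, Pham and Rosestolato [2]. They proved that the value function is a viscosity solution and left the comparison principle open.

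Even for the state space $\mathbb R^d$, the known second-order comparison theorems need special structure.

* **Control problems.** The papers [3, 4, 5] compare semisolutions with a value function. There the volatility does not depend on the law, and the common noise is not controlled. Zhou, Touzi and Zhang [6] remove these restrictions for one controller. They work on the space of processes, with singular test functions designed to avoid the Crandall–Ishii lemma.
* **Semilinear equations.** Daudin–Seeger [7] and Daudin–Jackson–Seeger [8] treat uncontrolled nondegenerate noise. The latter paper allows nonconvex Hamiltonians and common noise.
* **Fourier metrics.** Following Soner–Yan [9], Bayraktar, Ekren, He and Zhang [10, 11, 12] prove Ishii lemmas for a negative Sobolev distance, with a matrix inequality in finitely many auxiliary directions. The most recent paper [12] allows smooth state- and law-dependent common noise on $\mathbb R$, under structural conditions adapted to that distance.
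* **Lifting.** Cosso and Pham [13] derive Isaacs equations for McKean–Vlasov games and, in a remark, refer uniqueness to the Hilbert space theory [14]. That theory controls second derivatives through finite-rank projections. However, noise directions that depend on an arbitrary random action need not form a precompact subset of $L^2$.

We prove a theorem on sums for $W_2^2$ itself (Theorem 1). It gives well-posedness for Isaacs equations with bounded Lipschitz coefficients (Theorems 2 and 3). To my knowledge these results are new already for the state space $\mathbb R$. They also give a uniqueness theorem for the problem of [2] in the Markovian parabolic setting of [1]. As usual in infinite dimensions [14], we include a radial term in the test functions and assume continuity in a weaker norm. Theorem 4 shows that the distinction between our two notions of solution is necessary.

The main idea is the following. Kantorovich potentials already satisfy the Crandall–Ishii matrix inequality along an optimal plan, but they are not smooth. Mollifying the measures gives smooth potentials and creates a defect in the inequality. For fixed measures with bounded densities, the defect tends to zero. Averaging over many mollification scales makes it *uniformly* small. A further transport penalty forces the relevant measures to have bounded densities.

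## 2. Setting and results

### The equation

Let $H$ be a separable Hilbert space, possibly finite dimensional. Let $A\le0$ be self-adjoint with compact resolvent, and let $P_n$ project onto its first $n$ eigenvectors. Let $\mathbb A,\mathbb B$ be compact metric spaces and $H_0$ a separable Hilbert space. The coefficients
$$(f,b,\sigma,\gamma_1,\dots,\gamma_J):H\times\mathcal P_2(H)\times\mathbb A\times\mathbb B\to\mathbb R\times H\times L_2(H_0,H)\times H^J$$
are bounded, continuous, and Lipschitz in $(x,\mu)$ for $W_2$, uniformly in the actions. They describe a running cost $f$ and the dynamics
$$dX=(AX+b)\,dt+\sigma\,dW+\sum_j\gamma_j\,dW^{0,j},\tag{1}$$
where $W^0$ is the common noise.

Random variables live on standard probability spaces, which we extend freely. We write $u(t,X)$ for $u(t,\operatorname{Law}X)$. Fix $L$ such that the vectors of coefficients at $(X,\operatorname{Law}X,\alpha,\beta)$ and $(Y,\operatorname{Law}Y,\alpha,\beta)$ differ in $L^2$ by at most $L\|X-Y\|_2$. Put
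$$K=1+2L^2,\qquad B=(K-A)^{-1},\qquad |x|_B^2=\langle Bx,x\rangle,\qquad \mathfrak m(X)=\mathbb E(1+|X|^2)^2 .$$
Then $0\le -AB=I-KB\le I$ and $|x|_B^2\le|x|^2/K$. Let $W_B$ be the 2-Wasserstein distance for $|\cdot|_B$. In finite dimensions it is equivalent to $W_2$.

A function on $[0,T]\times\mathcal P_4(H)$ is *$B$-upper semicontinuous* if it is upper semicontinuous for $W_B$ on each set $[0,T]\times\{\mathfrak m\le R\}$. Lower semicontinuity and continuity are defined likewise.

Let $E$ be a compact metric space of *labels*. A *test function* is a function $\Phi(t,X,Z)$ of $t$ and $\operatorname{Law}(X,Z)\in\mathcal P_2(H\times E)$ with the following properties. It is $C^1$ in $t$. For bounded $\xi$, the map $s\mapsto\Phi(t,X+s\xi,Z)$ is $C^2$, with first and second derivatives at $0$ given by
$$\mathbb E\langle D\Phi,\xi\rangle,\qquad D^2\Phi[\xi]=\mathbb E\langle\Gamma_\Phi\xi,\xi\rangle+\mathbb E\langle\Lambda_\Phi\tilde\xi,\xi\rangle .$$
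A tilde denotes an independent copy. The quantities $D\Phi\in\operatorname{Dom}A$ and $\Gamma_\Phi\in L(H)$ are functions of $(t,\operatorname{Law}(X,Z),X,Z)$, and $\Lambda_\Phi\in L(H)$ also depends on $(\tilde X,\tilde Z)$. They are the Lions derivatives $\partial_\mu\Phi$, $\partial_x\partial_\mu\Phi$ and $\partial^2_\mu\Phi$. We require $\Phi,\partial_t\Phi,D\Phi,AD\Phi,\Gamma_\Phi,\Lambda_\Phi$ to be bounded and Lipschitz.

For $\Theta=\Phi+\kappa\mathfrak m$ with $\kappa\in\mathbb R$, set
$$F_\Theta(\alpha,\beta)=\mathbb E\Big[f+\langle b,D\Theta\rangle+\tfrac12\operatorname{tr}(\sigma\sigma^*\Gamma_\Theta)\Big]+\tfrac12\sum_jD^2\Theta[\gamma_j],$$
$$\mathcal L\Theta=\partial_t\Phi+\mathbb E\langle X,AD\Phi\rangle+\inf_\alpha\sup_\beta F_\Theta(\alpha,\beta).$$
The coefficients are evaluated at $(X,\operatorname{Law}X,\alpha,\beta)$. The action $\alpha$ is any random variable on an extension of the probability space, and $\beta$ is any random variable on a further extension. By gluing, $\mathcal L\Theta$ depends only on $t$ and $\operatorname{Law}(X,Z)$. If the $\gamma_j$ are uncontrolled, the optimization passes inside the expectation and gives the usual pointwise Isaacs Hamiltonian.

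**Definition.** A bounded $B$-upper semicontinuous $u$ is a *labelled subsolution* if, for all $E$, $\Phi$ and $\kappa>0$, we have $\mathcal L(\Phi+\kappa\mathfrak m)\ge0$ at every global maximum $(t,X,Z)$ of $u-\Phi-\kappa\mathfrak m$ with $t<T$. A bounded $B$-lower semicontinuous $v$ is a *labelled supersolution* if $\mathcal L(\Phi-\kappa\mathfrak m)\le0$ at every global minimum of $v-\Phi+\kappa\mathfrak m$ with $t<T$. Allowing only one-point label spaces defines *Crandall–Lions* sub- and supersolutions. A solution is both a sub- and a supersolution.

The unknown never depends on the label. A labelled solution is a Crandall–Lions solution that remains one when a motionless dummy coordinate is added to the state. Related auxiliary variables appear in [3, 4].

### Results

On $\mathbb R^d$, an *upper* or *lower shift function* is
$$\Phi(t,X,Z)=g\big(t,\mathbb E\,e(X+Z)\big)\pm\frac{\mathbb E|Z|^2}{2\lambda},\qquad Z\in L^2(\mathbb R^d),\tag{2}$$
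with sign $+$ or $-$ respectively. Here $\lambda>0$, $g$ is smooth, and $e=(e_1,\dots,e_k)$ consists of real trigonometric polynomials on a common torus, with $1,e_1,\dots,e_k$ linearly independent.

**Theorem 1 (theorem on sums).** Let $u,-v:[0,T]\times\mathcal P_2(\mathbb R^d)\to[-\infty,\infty)$ have compact superlevel sets and not be identically $-\infty$. For $\varepsilon>0$ let
$$m_0=\max\Big\{u(t,\mu)-v(s,\nu)-\frac{W_2^2(\mu,\nu)+(t-s)^2}{2\varepsilon}\Big\}.$$
For each $\eta>0$ there are an upper shift function $\Phi$ and a lower shift function $\Phi'$ such that $u-\Phi$ attains its maximum and $v-\Phi'$ attains its minimum. Any maximum point $(t,X,Z)$ and any minimum point $(s,Y,Z')$ can be coupled so that:

1. $u(t,X)-v(s,Y)-\big(\mathbb E|X-Y|^2+(t-s)^2\big)/2\varepsilon\ge m_0-\eta$.
2. $|\partial_t\Phi-\partial_s\Phi'|\le\eta$, and both $D\Phi$ and $D\Phi'$ are within $\eta$ of $(X-Y)/\varepsilon$ in $L^2$.
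3. For all random vectors with $|\xi|,|\zeta|\le1$, on any extension,
$$D^2\Phi[\xi]-D^2\Phi'[\zeta]\le\varepsilon^{-1}\mathbb E|\xi-\zeta|^2+\eta .$$

Consider the following nondegeneracy condition.

**(ND)** For each $n$ there is $c_n>0$ with $|\sigma^*y|\ge c_n|y|$ for all $y\in P_nH$ and all arguments of $\sigma$.

It holds, for example, if the idiosyncratic noise has an independent additive component with injective covariance.

**Theorem 2 (comparison).** If $u$ is a labelled subsolution, $v$ is a labelled supersolution, and $u(T,\cdot)\le v(T,\cdot)$, then $u\le v$. Under (ND), the same holds for Crandall–Lions sub- and supersolutions.

Let $G:\mathcal P_2(H)\to\mathbb R$ be bounded and uniformly $W_B$-continuous. We define an $N$-particle game with time step $h\le1$, where $T/h\in\mathbb N$. For $x\in H^N$ let $\mu^x$ be its empirical measure, and put
$$\bar x_i=(I-hA)^{-1}x_i,\qquad x_i^+=\bar x_i+hb_i+\sigma_i\Delta W^i+\sum_j\gamma_{j,i}\Delta W^{0,j}.$$
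The Wiener increments are independent, and the subscript $i$ on a coefficient means evaluation at $(\bar x_i,\mu^{\bar x},\alpha_i,\beta_i)$. Set $w(T,x)=G(\mu^x)$ and
$$w(t,x)=\min_{\alpha\in\mathbb A^N}\max_{\beta\in\mathbb B^N}\Big\{\frac hN\sum_if_i+\mathbb E\,w(t+h,x^+)\Big\}.\tag{3}$$

**Theorem 3 (existence and mean-field limit).**

(a) There is a unique labelled solution $u$ with $u(T,\cdot)=G$. Under (ND) it is also the unique Crandall–Lions solution.

(b) We have $w(t_N,x^N)\to u(t,\mu)$ whenever $h\to0$, $N\to\infty$, $t_N\to t$, and $\mu^{x^N}\to\mu$ in $W_B$ with bounded fourth moments.

(c) If $\mathbb B$ is a point and $J=0$, then $u$ is the value function of the McKean–Vlasov SPDE (1) with cost $\mathbb E\int_t^Tf\,ds+G(\operatorname{Law}X_T)$.

**Theorem 4 (labels are needed in general).** For the equation
$$\partial_tu+\int_{\mathbb R}\big||\partial_\mu u|-1\big|\,d\mu=0$$
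there are a bounded Lipschitz Crandall–Lions subsolution $u$ and supersolution $v$ with $u(T,\cdot)\le v(T,\cdot)$ and $u(0,\delta_0)>v(0,\delta_0)$.

## 3. Smoothing the squared distance

Let $\mathbb T=\mathbb R^d/(R\mathbb Z)^d$, with uniform probability measure $\ell$, and let $\mathcal W=\frac12W_2^2$ on $\mathcal P(\mathbb T)^2$. Call a function on $\mathcal P(\mathbb T)^2$ *smooth* if it equals $Q(\int e\,d\mu,\int e\,d\nu)$, with $Q\in C^\infty$ and $e$ as in (2). Call $(X,Y,V)$ *optimal* if $X,Y\in\mathbb T$, $V\in\mathbb R^d$, $X=Y+V$ in $\mathbb T$, and $\frac12\mathbb E|V|^2=\mathcal W(X,Y)$.

We use the following standard facts [15, 16]. Suppose $\mu,\nu$ have densities $p,q$. The optimal plan is unique. Kantorovich potentials $\varphi,\psi$ satisfy $\varphi(x)+\psi(y)\le\frac12d(x,y)^2$, with equality on the plan. They are $\operatorname{diam}(\mathbb T)$-Lipschitz, and their distributional Hessians are at most $I$. Almost surely $V=\nabla\varphi(X)=-\nabla\psi(Y)$. With Alexandrov Hessians,
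$$q(x-\nabla\varphi(x))\det(I-\nabla^2\varphi(x))=p(x)\qquad\mu\text{-a.e.}\tag{4}$$
If $p,q$ are smooth and positive, the potentials are smooth.

The potentials are twice differentiable almost everywhere. Expanding their defining inequality at an equality point gives, almost surely,
$$a\cdot\nabla^2\varphi(X)a+a'\cdot\nabla^2\psi(Y)a'\le|a-a'|^2\qquad(a,a'\in\mathbb R^d).\tag{5}$$

Choose even, strictly positive trigonometric polynomial densities $\rho_k\to\delta_0$, and put
$$\mathcal W_k(\mu,\nu)=\mathcal W(\rho_k*\mu,\rho_k*\nu).$$
Then $\mathcal W_k\to\mathcal W$ uniformly.

Each $\mathcal W_k$ is smooth. Indeed, the mollified densities lie in a compact finite-dimensional family of positive trigonometric polynomials. The linearization of (4) in $\varphi$ is
$$-\operatorname{div}\big(q(\mathrm{id}-\nabla\varphi)\operatorname{cof}(I-\nabla^2\varphi)\nabla\,\cdot\,\big).$$
This is an isomorphism between the mean-zero subspaces of $C^{2,1/2}$ and $C^{0,1/2}$, so the implicit function theorem applies.

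Let $\varphi_k,\psi_k$ be the potentials of the mollified measures. By duality, the linear derivatives of $\mathcal W_k$ are $\rho_k*\varphi_k$ and $\rho_k*\psi_k$.

For smooth $\Psi$, write $D^2\Psi[\xi,\zeta]$ for the second derivative of $\Psi(X+s\xi,Y+s\zeta)$ at $0$. Decompose $\xi=\bar\xi(X)+\xi'$ and $\zeta=\bar\zeta(Y)+\zeta'$, where $\bar\xi(X)=\mathbb E[\xi|X]$ and $\bar\zeta(Y)=\mathbb E[\zeta|Y]$. There is a coupling $\pi_k$ of $\mu$ and $\nu$ such that
$$D^2\mathcal W_k[\xi,\zeta]\le\int|\bar\xi(x)-\bar\zeta(y)|^2d\pi_k+\mathbb E\big[\xi'\cdot(\rho_k*\nabla^2\varphi_k)(X)\xi'+\zeta'\cdot(\rho_k*\nabla^2\psi_k)(Y)\zeta'\big].\tag{6}$$

To see this, note that by the chain rule the last expectation equals $D^2\mathcal W_k[\xi,\zeta]-D^2\mathcal W_k[\bar\xi,\bar\zeta]$. Glue $(X_k,N)\sim\mu\otimes\rho_k$ and $(Y_k,N')\sim\nu\otimes\rho_k$ so that $(X_k+N,Y_k+N',V_k)$ is optimal. Let $\pi_k=\operatorname{Law}(X_k,Y_k)$. Then
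$$\mathcal W_k(X+s\bar\xi(X),Y+s\bar\zeta(Y))\le\tfrac12\mathbb E|V_k+s(\bar\xi(X_k)-\bar\zeta(Y_k))|^2,$$
with equality at $s=0$. This proves (6). In particular,
$$|D_X\mathcal W_k|\le\operatorname{diam}\mathbb T,\qquad D^2\mathcal W_k[\xi,\zeta]\le2\mathbb E(|\xi|^2+|\zeta|^2).\tag{7}$$

For optimal $(X,Y,V)$ and $|\xi|,|\zeta|\le1$, define the *defect*
$$\Delta(\Psi)=\|D_X\Psi-V\|_2+\|D_Y\Psi+V\|_2+\big(D^2\Psi[\xi,\zeta]-\mathbb E|\xi-\zeta|^2\big)_+ .$$

**Lemma 5.** Fix $(X,Y,V,\xi,\zeta)$ as above, with $\mu,\nu\le M\ell$. Then $\Delta(\mathcal W_k)\to0$.

*Proof.* It suffices to argue along a subsequence on which the normalized potentials $\varphi_k,\psi_k$ converge uniformly. Their limits $\varphi,\psi$ are potentials for $(\mu,\nu)$. By semiconcavity, the gradients converge almost everywhere and boundedly. Hence the first two terms of the defect tend to zero.

Put $S_k=I-\nabla^2\varphi_k$ and $S=I-\nabla^2\varphi$. We show that $S_k\to S$ strongly on large sets. The use of the determinant for this purpose follows De Philippis–Figalli [17].

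Let $p_k=\rho_k*p$, $q_k=\rho_k*q$, $\tau_k=\mathrm{id}-\nabla\varphi_k$ and $\tau=\mathrm{id}-\nabla\varphi$. The map $\tau_k$ transports $p_k$ to $q_k$. So for continuous $0\le\tilde q\le M$,
$$\int|q_k-\tilde q|(\tau_k)\,d\mu\le M\|p-p_k\|_1+M\|q_k-\tilde q\|_1,\qquad\int|q-\tilde q|(\tau)\,d\mu\le M\|q-\tilde q\|_1 .$$
Approximating $q$ by $\tilde q$ gives $q_k\circ\tau_k\to q\circ\tau$ in $L^1(\mu)$. By (4), $\det S_k\to\det S>0$ in $\mu$-measure.

By Lusin's theorem, choose a compact $C\subset\{p>0\}$ with $\mu(C)$ close to $1$, on which $S$ is continuous and positive definite. Choose it also to carry none of the singular part of the distributional Hessian of $\varphi$. Extend $S^{-1}|_C$ to a continuous positive semidefinite matrix field. The positive matrix measures $S_k\ell$ converge weakly, and their limit equals $S\ell$ on $C$. Since $C$ is closed,
$$\limsup_k\int_C\operatorname{tr}M_k\,d\ell\le d\,\ell(C),\qquad M_k:=S^{-1/2}S_kS^{-1/2}.$$
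On the other hand, $\operatorname{tr}M_k\ge d(\det M_k)^{1/d}\to d$ in measure on $C$. Hence $\operatorname{tr}M_k\to d$ in $L^1(C)$. A positive matrix with trace near $d$ and determinant near $1$ is near $I$. Since $|M_k|\le\operatorname{tr}M_k$, it follows that $S_k\to S$ in $L^1(C)$.

Consequently
$$\rho_k*\nabla^2\varphi_k\le I-\rho_k*(1_CS_k),$$
and the right side tends to $I-1_CS$ in $L^1(\mu)$. Let $\mu(C)\to1$, argue in the same way for $\psi$, and use (5). The last expectation in (6) then has upper limit at most $\mathbb E|\xi'-\zeta'|^2$.

By uniqueness of the optimal plan, $\pi_k\to\operatorname{Law}(X,Y)$. The marginals of $\pi_k$ are fixed, so we may approximate $\bar\xi,\bar\zeta$ in $L^2$ by continuous functions. This shows that the integral in (6) tends to $\mathbb E|\bar\xi(X)-\bar\zeta(Y)|^2$. Finally, $X$ and $Y$ are functions of each other, so $\bar\xi(X)-\bar\zeta(Y)=\mathbb E[\xi-\zeta|X]$. The two bounds therefore add up to $\mathbb E|\xi-\zeta|^2$. ∎

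**Proposition 6.** For all $M,\eta>0$ there are a finite convex combination $\Psi$ of the $\mathcal W_k$ and a neighbourhood $\mathcal N$ of $\{\mu,\nu\le M\ell\}$ with the following properties. We have $|\Psi-\mathcal W|\le\eta$ everywhere. Moreover, $\Delta(\Psi)<\eta$ for all optimal $(X,Y,V)$ with marginals in $\mathcal N$ and all $|\xi|,|\zeta|\le1$.

*Proof.* The laws of all admissible tuples $(X,Y,V,\xi,\zeta)$ form a weakly compact set $\mathcal K$. Those with $\mu,\nu\le M\ell$ form a closed subset $\mathcal K_M$. For smooth $\Psi$, the defect is continuous on $\mathcal K$.

By (7) and Lemma 5, $\Delta(\mathcal W_k)\to0$ boundedly and pointwise on $\mathcal K_M$. Dominated convergence gives weak convergence in $C(\mathcal K_M)$. By Mazur's lemma, some convex combination with arbitrarily large indices satisfies $\sum a_k\Delta(\mathcal W_k)<\eta$ on $\mathcal K_M$. The defect is convex in $\Psi$, so $\Psi=\sum a_k\mathcal W_k$ satisfies $\Delta(\Psi)<\eta$ there.

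The marginals of the compact set $\{\Delta(\Psi)\ge\eta\}\subset\mathcal K$ form a compact set disjoint from $\{\mu,\nu\le M\ell\}$. Let $\mathcal N$ be its complement. ∎

## 4. Proof of the theorem on sums

The next lemma plays the role of Jensen's lemma in the classical proof. It is related to the density bound for Wasserstein barycenters [18].

**Lemma 7.** Let $\Psi$ be a finite convex combination of the $\mathcal W_k$, and let $\lambda,\varepsilon,\vartheta>0$. Put $c_*=\lambda^{-1}+\varepsilon^{-1}+\vartheta$. For any $\mu,\nu'$, every minimizer $\mu'$ of
$$\rho\mapsto\lambda^{-1}\mathcal W(\mu,\rho)+\varepsilon^{-1}\Psi(\rho,\nu')+\vartheta\mathcal W(\rho,\ell)$$
satisfies $\mu'\le(c_*/\vartheta)^d\ell$.

*Proof.* Let $\varphi$ be the linear derivative of $\Psi(\cdot,\nu')$ at $\mu'$, so that $\nabla^2\varphi\le I$. Glue optimal plans to obtain a law $\Pi$ with marginals $\mu,\mu',\ell$. Differentiating along segments of measures shows that $\Pi$ minimizes the integral of
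$$c(x,y,r)=\frac{d(x,y)^2}{2\lambda}+\frac{\varphi(y)}\varepsilon+\frac\vartheta2d(y,r)^2$$
among laws with first marginal $\mu$ and third marginal $\ell$.

Take two points $(x_i,y_i,r_i)$ in its support. Then $y_i$ minimizes $c(x_i,\cdot,r_i)$. Cyclical monotonicity for the cost $\min_yc(x,y,r)$ gives, for every $w$,
$$c(x_1,y_1,r_1)+c(x_2,y_2,r_2)\le c(x_1,y_1+w,r_2)+c(x_2,y_2-w,r_1).$$

Choose lifts to $\mathbb R^d$ for which $|y_1-y_2|$, $|x_i-y_i|$ and $|r_i-y_i|$ equal the torus distances. Put
$$h_i(y)=\frac{|y-x_i|^2}{2\lambda}+\frac{\varphi(y)}\varepsilon+\frac\vartheta2|y|^2.$$
We have $c(x_i,y,r)\le h_i(y)-\vartheta y\cdot r+\vartheta|r|^2/2$, with equality at $(y_i,r_i)$. Thus $\nabla h_i(y_i)=\vartheta r_i$. Since $\nabla^2h_i\le c_*I$, the monotonicity inequality yields
$$0\le2\vartheta(r_1-r_2)\cdot w+c_*|w|^2+\vartheta(y_1-y_2)\cdot(r_1-r_2).$$
Taking $w=-\vartheta(r_1-r_2)/c_*$ gives $|r_1-r_2|\le(c_*/\vartheta)|y_1-y_2|$. So a $(c_*/\vartheta)$-Lipschitz map $\tau$ on the support of $\mu'$ transports $\mu'$ to $\ell$. For compact $C$ in that support, $\mu'(C)\le\ell(\tau C)\le(c_*/\vartheta)^d\ell(C)$. ∎

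*Proof of Theorem 1.* Fix small $\delta,\lambda>0$ and a large period $R$. Choose $\vartheta>0$ with $\vartheta(1+\operatorname{diam}^2\mathbb T)\le\delta$. Take $\Psi$ and $\mathcal N$ from Proposition 6, with $M=(c_*/\vartheta)^d$ and accuracy $\varepsilon\delta$.

**Step 1: forcing bounded densities.** Put $\mathcal W_\infty=\mathcal W$. For $k\le\infty$ define
$$\Xi_k(\mu',\nu')=\varepsilon^{-1}\Psi(\mu',\nu')+\vartheta\mathcal W_k(\mu',\ell)+\vartheta\mathcal W_k(\nu',\ell),$$
$$\mathcal J_k=u(t,X)-v(s,Y)-\frac{(t-s)^2}{2\varepsilon}-\frac{\mathbb E|Z|^2+\mathbb E|Z'|^2}{2\lambda}-\Xi_k(\mu',\nu'),$$
where $\mu',\nu'$ are the laws of $X+Z$ and $Y+Z'$ on $\mathbb T$.

Taking $Z=Z'=0$ shows $\sup\mathcal J_\infty\ge m_0-2\delta$. On $\{\mathcal J_\infty\ge m_0-1\}$,
$$\operatorname{Law}X,\ \operatorname{Law}Y\text{ lie in a fixed }W_2\text{-compact set},\qquad\mathbb E|Z|^2+\mathbb E|Z'|^2\le C\lambda.\tag{8}$$
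Neither the compact set nor $C$ depends on $\delta,\lambda,R$.

By (8) and upper semicontinuity, maximizing sequences for $\mathcal J_\infty$ accumulate in law at maximizers. At a maximizer, Lemma 7 gives $\mu',\nu'\le M\ell$. Hence there is $\delta'\in(0,\delta)$ such that every $\delta'$-maximizer of $\mathcal J_\infty$ has $(\mu',\nu')\in\mathcal N$. Fix a finite $k$ with $|\Xi_k-\Xi_\infty|\le\delta'/4$. Every $\delta'/2$-maximizer of $\mathcal J_k$ is then a $\delta'$-maximizer of $\mathcal J_\infty$.

**Step 2: finitely many moments.** Write $\Xi_k=Q(\int e\,d\mu',\int e\,d\nu')$ and define
$$u_1(t,m)=\sup\{u(t,X)-\mathbb E|Z|^2/2\lambda:\ \mathbb E\,e(X+Z)=m\}.$$
Define $v_1$ symmetrically, as an infimum. The functions $u_1,-v_1$ have compact superlevel sets, and their finite values are attained.

Apply the finite-dimensional theorem on sums [19, Theorem 3.2] at a maximum of
$$u_1(t,m)-v_1(s,m')-Q(m,m')-(t-s)^2/2\varepsilon,$$
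after restricting to sufficiently large superlevel sets. Pass from limiting jets to nearby jets, and enlarge the Hessians slightly to make the contacts strict. This gives a $\delta'/2$-maximizer $(t,m,s,m')$ and smooth functions $g,g'$. The only maximum of $u_1-g$ is $(t,m)$, and the only minimum of $v_1-g'$ is $(s,m')$. Up to errors as small as we wish, at these points
$$\partial_tg=\partial_sg',\qquad(\nabla_mg,-\nabla_{m'}g')=\nabla Q,\qquad\begin{pmatrix}\nabla_m^2g&0\\0&-\nabla_{m'}^2g'\end{pmatrix}\le\nabla^2Q .$$
Let $\Phi,\Phi'$ be the corresponding shift functions.

**Step 3: the estimates.** Any maximum point of $u-\Phi$ and any minimum point of $v-\Phi'$ together form a $\delta'/2$-maximizer of $\mathcal J_k$. Couple them so that $(X+Z,Y+Z',V)$ is optimal on $\mathbb T$. The chain rule, Proposition 6 and (7) give assertions 1–3, with errors $O(\delta)$ and with $V$ in place of $X-Y$.

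It remains to compare these two vectors. Let $D=X-Y+Z-Z'$. Then $|V|\le|D|$, and $V=D$ when $|D|<R/2$. By (8) and uniform integrability of $|X|^2$ and $|Y|^2$,
$$\|X-Y-V\|_2\le C\sqrt\lambda+o(1)\qquad(R\to\infty),$$
uniformly in the other parameters. Choosing $\delta,\lambda,R$ suitably completes the proof. ∎

## 5. Comparison

We record three elementary facts.

**(F1) Compactness.** Suppose $\mathfrak m(X_n)$ is bounded and the labels $Z_n$ lie in a fixed compact space. Balls of $H$ are $|\cdot|_B$-compact. So a subsequence can be realized with $\mathbb E|X_n-X|_B^2\to0$ and $Z_n\to Z$ almost surely, and then $\mathfrak m(X)\le\liminf\mathfrak m(X_n)$. Test functions are continuous under this convergence, since $B^{-1}D\Phi$ is bounded.

If also $\mathfrak m(X_n)\to\mathfrak m(X)$, then $X_n\to X$ in $L^4(H)$. This follows from uniform convexity of $L^4(\mathbb R\times H)$, applied to $(1,X_n)$. We then call the convergence *strong*.

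Consequently, let $u$ be bounded and $B$-upper semicontinuous, and let $\kappa>0$. Every maximizing sequence for $u-\Phi-\kappa\mathfrak m$ has a subsequence converging strongly to a maximizer. Indeed, both $u-\Phi$ and $-\kappa\mathfrak m$ are upper semicontinuous, so both must converge to their values at the limit.

**(F2) Traces.** Suppose $D^2\Theta[\xi]-D^2\Theta'[\zeta]\le c\,\mathbb E|\xi-\zeta|_B^2+\eta$ for all $|\xi|,|\zeta|\le1$. If random Hilbert–Schmidt operators satisfy $\|\sigma\|^2+\|\sigma'\|^2\le C_0$, then
$$\mathbb E\operatorname{tr}(\sigma\sigma^*\Gamma_\Theta-\sigma'\sigma'^*\Gamma_{\Theta'})\le c\,\mathbb E\|B^{1/2}(\sigma-\sigma')\|^2+C_0\eta .$$
To see this, take an orthonormal basis $(k_i)$ of $H_0$. Draw an index $i$ with conditional probability $q_i$ proportional to $|\sigma k_i|^2+|\sigma'k_i|^2$. With an independent fair sign, put $(\xi,\zeta)=\pm q_i^{-1/2}(\sigma k_i,\sigma'k_i)$. These vectors are bounded by $\sqrt{C_0}$ and conditionally centred, so the $\Lambda$ terms vanish. When $\sigma=\sigma'$, only the case $\xi=\zeta$ is used.

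**(F3) Stability.** On a common probability space, $\inf\sup F-\inf\sup F'\le\sup(F-F')$. In particular, $\mathcal L\Theta$ is continuous under strong convergence.

A *shift function on $H$* is a function (2) evaluated at $\pi X$, where $\pi=B^{1/2}P_n$ and $P_nH$ is identified with Euclidean space. At the extrema considered below, $Z$ lies in a fundamental cube, because subtracting a period does not change $e(\pi X+Z)$. Labelled subsolutions therefore have the following property.

**(S)** The function $u$ is bounded and $B$-upper semicontinuous. For every upper shift function $\Phi$ and every $\kappa>0$, the function $u-\Phi-\kappa\mathfrak m$ has some maximum point at which $t=T$ or $\mathcal L(\Phi+\kappa\mathfrak m)\ge0$.

Let (S′) be the symmetric property, which labelled supersolutions have. The next result contains the first part of Theorem 2.

**Proposition 8.** If $u$ satisfies (S), $v$ satisfies (S′), and $u(T,\cdot)\le v(T,\cdot)$, then $u\le v$.

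*Proof.* Suppose not. There is $c>0$ such that, for all small $\kappa$, the functions
$$U=u-\kappa\mathfrak m-c(T-t),\qquad V=v+\kappa\mathfrak m$$
satisfy $\max(U-V)>0$. Let
$$M_\varepsilon=\max\Big\{U(t,\mu)-V(s,\nu)-\frac{W_B^2(\mu,\nu)+(t-s)^2}{2\varepsilon}\Big\}.$$
At its maximizers, $\kappa(\mathfrak m(\mu)+\mathfrak m(\nu))\le\|u\|_\infty+\|v\|_\infty$. By compactness and the usual penalization argument, $W_B^2(\mu,\nu)/\varepsilon\to0$ uniformly over the maximizers, and they accumulate at maxima of $U-V$. Hence they all have $t,s<T$ when $\varepsilon$ is small. Fix such an $\varepsilon$.

For $\pi=B^{1/2}P_n$, put
$$U_n(t,\rho)=\sup_{\pi_\#\mu=\rho}U(t,\mu),\qquad V_n(s,\rho)=\inf_{\pi_\#\nu=\rho}V(s,\nu).$$
These functions satisfy the hypotheses of Theorem 1, with $m_0\ge M_\varepsilon$. Apply it with accuracy $\eta_n$, where $\eta_n\|B^{-1/2}P_n\|\to0$, to obtain $\Phi_n,\Phi_n'$. Choose extremal points $(t_n,X_n,Z_n)$ and $(s_n,Y_n,Z_n')$ using (S) for $\Phi_n+c(T-t)$ and (S′) for $\Phi_n'$. Their projections are extremal for $U_n-\Phi_n$ and $V_n-\Phi_n'$. Couple them as in Theorem 1, and set $D_n=X_n-Y_n$.

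By assertion 1, the moments are bounded. Since $\|B(I-P_n)\|\to0$, we obtain
$$U(t_n,X_n)-V(s_n,Y_n)-\frac{\mathbb E|D_n|_B^2+(t_n-s_n)^2}{2\varepsilon}\ge M_\varepsilon-o(1).$$
As in (F1), a subsequence converges strongly to a maximizer $(t,\mu,s,\nu)$, and $\mathbb E|D_n|_B^2\to W_B^2(\mu,\nu)$. In particular, $t_n,s_n<T$ eventually and $\|(I-P_n)D_n\|_2\to0$. Assertion 2 now gives
$$B^{-1}D\Phi_n=D_n/\varepsilon+o(1),\qquad B^{-1}D\Phi_n'=D_n/\varepsilon+o(1)\qquad\text{in }L^2(H).$$

Subtract the two viscosity inequalities and use (F3). Up to $o(1)$, the contributions are as follows.

* The time derivatives give $-c$.
* The terms with $A$ give $\varepsilon^{-1}\mathbb E(K|D_n|_B^2-|D_n|^2)$.
* The running cost gives at most $L\|D_n\|_2\le\mathbb E|D_n|^2/4\varepsilon+L^2\varepsilon$.
* By assertion 3 and (F2), the drift and both noises give at most $(2\varepsilon)^{-1}\mathbb E(|D_n|_B^2+L^2|D_n|^2/K)$.
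* The radial terms give at most $C\kappa(\mathfrak m(\mu)^{3/4}+\mathfrak m(\nu)^{3/4})\le C\kappa^{1/4}$.

Since $K\ge2L^2$, the total coefficient of $\mathbb E|D_n|^2$ is negative. Letting $n\to\infty$ gives
$$c\le(K+1)W_B^2(\mu,\nu)/\varepsilon+L^2\varepsilon+C\kappa^{1/4}.$$
Letting $\varepsilon\to0$ and then $\kappa\to0$ gives a contradiction. ∎

## 6. Removing the labels

The following proposition completes the proof of Theorem 2. We eliminate the label by an entropic minimization. Ellipticity then forces the label to be almost a function of the state.

**Proposition 9.** Under (ND), Crandall–Lions subsolutions satisfy (S), and Crandall–Lions supersolutions satisfy (S′).

*Proof.* We treat subsolutions. The argument does not use the order of $\inf$ and $\sup$, so the other case follows by changing signs. Fix an upper shift function $\Phi$, with $Z\in\mathbb R^n$, and put $U=u-\kappa\mathfrak m$.

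**Step 1: entropic approximation.** Let $\mathsf N_\delta$ be the centred Gaussian law on $\mathbb R^n$ with covariance $\lambda\delta I$. Let $\operatorname{Ent}(Z|X)$ be the relative entropy of $\operatorname{Law}(X,Z)$ with respect to $\operatorname{Law}X\otimes\mathsf N_\delta$. Define
$$\Phi^\delta(t,X,Z)=g(t,\mathbb E\,e(\pi X+Z))+\delta\operatorname{Ent}(Z|X).$$
Talagrand's Gaussian transport inequality [20], applied conditionally on $X$, gives
$$\|Z\|_2\le\big(2\lambda\delta\operatorname{Ent}(Z|X)\big)^{1/2}+(n\lambda\delta)^{1/2}.\tag{9}$$
By tightness and lower semicontinuity of entropy, $U-\Phi^\delta$ has a maximizer $(\hat t,\hat X,\hat Z)$. Both $\mathfrak m(\hat X)$ and $\delta\operatorname{Ent}(\hat Z|\hat X)$ are bounded independently of $\delta$.

If $N\sim\mathsf N_\delta$ is independent of $(X,Z)$, convexity of entropy gives $\delta\operatorname{Ent}(Z+N|X)\le\mathbb E|Z|^2/2\lambda$. Together with (9), this shows that $(\hat t,\hat X,\hat Z)$ is a maximizing sequence for $U-\Phi$ as $\delta\to0$. If $\hat t=T$ along a subsequence, reduce $\hat Z$ modulo periods and use (F1) to obtain (S). We may therefore assume $\hat t<T$.

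**Step 2: an unlabelled test function.** For $\theta\in\mathbb R^k$ put
$$h_\theta(y)=-\delta\log\int\exp\big(-\theta\cdot e(y+z)/\delta\big)\,\mathsf N_\delta(dz).$$
Given $X$, let $Z_\theta$ have the Gibbs law defined by this integral at $y=\pi X$. The Gibbs variational inequality states that
$$\delta\operatorname{Ent}(Z|X)+\theta\cdot\mathbb E\,e(\pi X+Z)\ge\mathbb E\,h_\theta(\pi X),\tag{10}$$
with equality exactly for the conditional law of $Z_\theta$.

Let $\hat\theta=\nabla_mg$ at the maximizer. Vary the conditional law of $\hat Z$ along segments and use convexity of entropy. This shows that it minimizes the left side of (10) for $\theta=\hat\theta$. It is therefore the conditional law of $Z_{\hat\theta}$.

Put $m(\theta,X)=\mathbb E\,e(\pi X+Z_\theta)$ and
$$\mathcal I(t,\theta,X)=\Phi^\delta(t,X,Z_\theta)=g(t,m(\theta,X))+\mathbb E\,h_\theta(\pi X)-\theta\cdot m(\theta,X).$$
The point $(\hat t,\hat\theta,\hat X)$ maximizes $U-\mathcal I$. Hence $\nabla_\theta\mathcal I=0$ and $S:=\nabla_\theta^2\mathcal I\ge0$ there. For $\eta>0$ define
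$$\Phi^\flat(t,X)=\mathcal I\big(t,\ \hat\theta-(S+\eta I)^{-1}\nabla_\theta\mathcal I(\hat t,\hat\theta,X),\ X\big).$$
This is an unlabelled test function, and $U-\Phi^\flat$ is maximal at $(\hat t,\hat X)$. Differentiation at that point gives $\partial_t\Phi^\flat=\partial_t\Phi$ and
$$D\Phi^\flat=\pi\nabla h_{\hat\theta}(\pi\hat X)=\mathbb E[D\Phi|\hat X],\qquad\Gamma_{\Phi^\flat}=\pi\nabla^2h_{\hat\theta}(\pi\hat X)\pi=\pi\Big(\frac I\lambda-\frac{\operatorname{Cov}(\hat Z|\hat X)}{\lambda^2\delta}\Big)\pi.\tag{11}$$

**Step 3: its full Hessian.** Let $|\xi|\le1$, and draw $\hat Z$ conditionally independently of $\xi$ given $\hat X$. We claim that, for small $\eta$ independent of $\xi$,
$$D^2\Phi^\flat[\xi]\le D^2\Phi(\hat t,\hat X,\hat Z)[\xi]+\delta.\tag{12}$$
Let $q(w)$ be the second derivative of $\mathcal I(\hat t,\hat\theta+sw,\hat X+s\xi)$ at $s=0$. It has the form $w\cdot Sw+2w\cdot a+q(0)$. By construction, $D^2\Phi^\flat[\xi]=q(w_0)$, where $w_0=-(S+\eta I)^{-1}a$ minimizes $q(w)+\eta|w|^2$.

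The matrix $\nabla_\theta m=-\delta^{-1}\mathbb E\operatorname{Cov}(e(\pi\hat X+\hat Z)|\hat X)$ is invertible, because $1,e_1,\dots,e_k$ are linearly independent. For small $s$ we can therefore solve
$$m(\theta_s,\hat X+s\xi)=\mathbb E\,e(\pi(\hat X+s\xi)+\hat Z),\qquad\theta_0=\hat\theta,$$
with $|\dot\theta_0|\le C_\delta$ uniformly in $\xi$. By data processing and conditional independence, $\operatorname{Ent}(\hat Z|\hat X+s\xi)\le\operatorname{Ent}(\hat Z|\hat X)$. Hence (10) gives
$$\mathcal I(\hat t,\theta_s,\hat X+s\xi)\le g\big(\hat t,\mathbb E\,e(\pi(\hat X+s\xi)+\hat Z)\big)+\delta\operatorname{Ent}(\hat Z|\hat X),$$
with equality at $s=0$. Thus $q(\dot\theta_0)\le D^2\Phi[\xi]$. Choosing $\eta C_\delta^2\le\delta$ proves (12).

**Step 4: ellipticity.** The subsolution property gives $\mathcal L(\Phi^\flat+\kappa\mathfrak m)\ge0$. By (11) and (12), every term apart from the covariance term is bounded above, independently of $\delta$ and the actions. Condition (ND) therefore yields
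$$\mathbb E\operatorname{tr}\operatorname{Cov}(\hat Z|\hat X)\le C\delta.$$
Put $\bar Z=\mathbb E[\hat Z|\hat X]=-\lambda\nabla h_{\hat\theta}(\pi\hat X)$. This variable is bounded uniformly in $\delta$, and $\|\hat Z-\bar Z\|_2\le C\sqrt\delta$. Replacing $\hat Z$ by $\bar Z$ changes $\Phi$ and its derivatives by $O(\sqrt\delta)$. By (11), (12), (F2) and (F3),
$$\mathcal L(\Phi+\kappa\mathfrak m)(\hat t,\hat X,\bar Z)\ge-C\sqrt\delta.$$
The points $(\hat t,\hat X,\bar Z)$ still form a maximizing sequence for $U-\Phi$. Facts (F1) and (F3) now give (S). ∎

## 7. Proof of Theorem 3

We follow the monotone scheme method of Barles–Souganidis [21]. Regard $x\in H^N$ as a random variable on the uniform space $\{1,\dots,N\}$. Write $\|x\|$ and $\|x\|_B$ for its $L^2$ norms.

**Compactness.** Run $x$ and $y$ with the same actions and noise. Put $D=x-y$ and $\bar D=\bar x-\bar y$. From $D=\bar D-hA\bar D$ we get
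$$\|\bar D\|_B^2+2h\|\bar D\|^2\le(1+2Kh)\|D\|_B^2.$$
The Lipschitz assumption and $K\ge2L^2$ give $\mathbb E\|x^+-y^+\|_B^2\le(1+h)\|\bar D\|_B^2+h\|\bar D\|^2$. Hence
$$\mathbb E\|x^+-y^+\|_B^2+h\|\bar D\|^2\le(1+Ch)\|D\|_B^2.\tag{13}$$
Similarly, $0\le-AB\le I$ gives $\|\bar x-y\|_B^2\le\|x-y\|_B^2+h\|y\|^2/2$. Hence
$$\mathbb E\|x^+-y\|_B^2\le(1+h)\|x-y\|_B^2+Ch(1+\|y\|^2).\tag{14}$$

For $a\ge1$ let $\omega(a)=\sup_{\mu,\nu}\{G(\mu)-G(\nu)-aW_B^2(\mu,\nu)\}$, which tends to zero as $a\to\infty$. The running costs of one step differ by at most $ha\|\bar D\|^2+hL^2/4a$. Use backward induction in (3), first with (13) at equal times and then with (14). For grid times $t\le s$ this gives
$$|w(t,x)-w(s,y)|\le Ca\big(W_B^2(\mu^x,\mu^y)+(s-t)(1+\|y\|^2)\big)+\omega(a)+C/a.\tag{15}$$
We used permutation invariance of $w$ to replace $\|x-y\|_B$ by $W_B$.

The functions $w$ are uniformly bounded, and every measure in $\mathcal P_4$ is a $W_4$-limit of $N$-point empirical measures. By (15) and a diagonal argument, every sequence $(h,N)\to(0,\infty)$ has a subsequence converging as in (b). Its limit $u$ is bounded and $B$-continuous, with $u(T,\cdot)=G$.

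**The limit is a solution.** Suppose $u-\Theta$, with $\Theta=\Phi+\kappa\mathfrak m$, is maximal at $(t_0,X_0,Z_0)$, where $t_0<T$. We may assume that this maximum is unique in law. To arrange this, add to $\Phi$ the function
$$(t-t_0)^2+\sum_ic_i\big(\mathbb E\phi_i(X,Z)-\mathbb E\phi_i(X_0,Z_0)\big)^2.$$
Here $(\phi_i)$ is a countable measure-determining family of products of Lipschitz functions of $z$ and trigonometric functions of some $P_nx$. If the $c_i>0$ are small enough, the sum is a test function and changes $\mathcal L\Theta$ at the maximum arbitrarily little.

Choose $h^2$-maximizers $(t,x,z)$ of $w-\Theta$ over grid times and $H^N\times E^N$. As in (F1), they converge strongly to $(t_0,X_0,Z_0)$. In particular, $\bar x-x\to0$ in $L^4$. Equation (3) gives
$$-h^2\le\min_\alpha\max_\beta\Big\{\frac hN\sum_if_i+\mathbb E\,\Theta(t+h,x^+,z)-\Theta(t,x,z)\Big\}.$$
We have $\mathfrak m(\bar x)\le\mathfrak m(x)$. Since $\bar x-x=hA\bar x$,
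$$\Phi(t,\bar x,z)-\Phi(t,x,z)=h\,\mathbb E\langle X_0,AD\Phi(t_0,X_0,Z_0)\rangle+o(h).$$
Expand $\Theta$ to second order at $\bar x$. The expected remainder is $O(h^{3/2})$, uniformly in the actions. By independence, the idiosyncratic noises contribute only $O(h/N)$ to the $\Lambda$ term. Therefore
$$0\le\partial_t\Phi+\mathbb E\langle X_0,AD\Phi\rangle+\min_{\mathbb A^N}\max_{\mathbb B^N}F_\Theta(t,\bar x,z;\alpha,\beta)+o(1).$$

The min–max converges to the inf–sup in $\mathcal L\Theta(t_0,X_0,Z_0)$. Indeed, $F_\Theta$ is continuous in $t$ and in the $W_4$ law of $(X,Z,\alpha,\beta)$. Moreover, suppose $N$-point empirical laws converge in $W_4$, and consider their extensions by one compact coordinate. Every sequence of such extensions has a convergent subsequence. Conversely, every extension of the limit is a limit of $N$-point extensions: approximate it by $N$ points and match the original coordinates by an optimal permutation. Applying these two observations to $\beta$ and then to $\alpha$ proves the convergence.

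Thus $u$ is a labelled subsolution. The supersolution proof is the same with the signs reversed. Theorem 2 gives uniqueness, and hence convergence of the whole family. This proves (a) and (b).

**The control problem.** As in [2], controls are progressively measurable for the filtration generated by $W$ and an independent atomless initial $\sigma$-field. By [2, Section 3], the value function $V$ depends only on the initial law and satisfies
$$V(t,X_t)=\inf_\alpha\Big\{\mathbb E\int_t^{t+h}f\,ds+V(t+h,X_{t+h})\Big\}.\tag{16}$$
Apply Itô's formula to the semimartingales $P_nX$ and let $n\to\infty$. This gives the continuous-time versions of (13) and (14). So $V$ satisfies (15) and is $B$-continuous. For a shift function $\Phi$, an initial label $Z$, and $\Theta=\Phi+\kappa\mathfrak m$ with $\kappa>0$, the same computation gives
$$\mathbb E\int_t^{t+h}f\,ds+\Theta(t+h,X_{t+h},Z)-\Theta(t,X_t,Z)\le\int_t^{t+h}\big(\partial_s\Phi+\mathbb E\langle X_s,AD\Phi\rangle+F_\Theta(\alpha_s)\big)ds.$$
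The inequality is reversed for $\kappa<0$. Also $X_s\to X_t$ in $L^4$ as $s\downarrow t$, uniformly in the control.

At a maximum of $V-\Theta$, insert into (16) an arbitrary initial random action, held constant in time. At a minimum, insert an $h^2$-optimal control and use $F_\Theta(\alpha_s)\ge\inf_\alpha F_\Theta(\alpha)$. Dividing by $h$ and letting $h\to0$ gives (S) and (S′). Proposition 8 yields $V=u$. ∎

## 8. Proof of Theorem 4

Put $\varrho(p)=||p|-1|$. The equation is the case $H=\mathbb R$, $A=\sigma=0$, $J=0$, $\mathbb A=\mathbb B=\{\pm1\}$, $b=\beta$ and $f=-\alpha\beta$. The example uses the gap between interval partitions and general mean-preserving contractions, known as bi-pooling in information design [22].

**The supersolution.** Take a bounded smooth odd function $\chi$ with $0\le\chi'\le1$ and $\chi'=1$ on $[-T-2,T+2]$. Take a smooth nondecreasing $\omega$ equal to $0$ on $(-\infty,T+1]$ and to $1$ on $[T+2,\infty)$. The smooth functions
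$$\chi_\pm(t,x)=\pm\chi(x)+(T-t)\,\omega(|x|+T-t)$$
satisfy $\partial_t\chi_\pm+\varrho(\partial_x\chi_\pm)\le0$. Let
$$v(t,\mu)=\min\mathbb E\,\chi_P(t,X),$$
where the minimum is over couplings of $X\sim\mu$ with a fair sign $P$.

Suppose $\Theta$ touches $v$ from below at a time $t<T$. For an optimal $P$, it also touches $\mathbb E\chi_P$ from below. Thus $D\Theta=\partial_x\chi_P$ and $\partial_t\Theta\le\mathbb E\,\partial_t\chi_P$. So $v$ is a supersolution, and $v(0,\delta_0)=0$.

**The subsolution.** With $\tilde X$ an independent copy of $X$, put
$$u_0(t,X)=-2\,\mathbb E|X-\tilde X|+\frac{T-t}{32},\qquad u=\max(u_0,-\|\chi\|_\infty).$$
Constants are subsolutions. It therefore suffices to consider an unlabelled $\Theta$ touching $u_0$ from above. Then $\partial_t\Theta\ge-1/32$. Since $D\Theta$ is a function of $X$, differentiating along smooth vector fields gives
$$D\Theta=-4\int\operatorname{sign}(X-y)\,\mu(dy),\qquad\operatorname{sign}0=0.$$

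Represent $X$ as a nondecreasing function of a uniform variable $U$ on $[-4,4]$. Its level sets partition $[-4,4]$ into intervals, possibly single points. The variable $-D\Theta$ is the midpoint of the interval containing $U$.

If every interval meeting $(7/2,4]$ has midpoint at least $3/2$, then $\mathbb E\varrho(D\Theta)\ge\frac1{16}\cdot\frac12$. The symmetric statement holds at the left end. Otherwise, there are intervals of length greater than $4$ meeting $(7/2,4]$ and $[-4,-7/2)$ respectively, and they must coincide. This interval contains $[-7/2,7/2]$ and has midpoint in $[-1/4,1/4]$, so $\mathbb E\varrho(D\Theta)\ge\frac78\cdot\frac34$. In every case $\mathbb E\varrho(D\Theta)\ge1/32$. Thus $u$ is a Crandall–Lions subsolution.

Both $u$ and $v$ are bounded and Lipschitz. At time $T$ we have $v\ge-\|\chi\|_\infty$ and
$$\mathbb E[P\chi(X)]=\mathbb E[P(\chi(X)-\chi(\tilde X))]\ge-\mathbb E|X-\tilde X|.$$
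Hence $u(T,\cdot)\le v(T,\cdot)$. However, $u(0,\delta_0)=T/32>0=v(0,\delta_0)$. ∎
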